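\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\newtheorem{rem}[defn]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{conj}[defn]{Conjecture}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\FF{\mathcal{F}}
\def\KK{\mathcal{K}}
\def\MM{\mathcal{M}}
\def\OO{\mathcal{O}}
\def\TT{\mathcal{T}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Counterexamples to the Generalized Bogomolov-Gieseker Inequality]{Counterexamples to the Generalized Bogomolov-Gieseker Inequality from Line Bundles, Blow Ups and Finite Covers}
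\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a threefold carries a line bundle violating the inequality conjectured by Bayer, Macr\`i and Toda if and only if its cubic intersection form is not hyperbolic, and that the inequality fails for every polarization on every blow up of a point. Moreover, every polarized threefold has a finite cover, with the same fundamental group and Picard group, on which the inequality fails by an arbitrarily large margin. This gives simply connected counterexamples in $\P^7$ whose Picard group is generated by the hyperplane class.
\end{abstract}

\maketitle

\section{Introduction}

Stability conditions on triangulated categories go back to Bridgeland \cite{Bri07}. Bayer, Macr\`i and Toda \cite{BMT14} showed how to construct them on a threefold $X$ from a conjectural bound on the third Chern character of tilt semistable objects. The bound depends on a polarization $H$, a number $\alpha>0$ and a real divisor class $B$. It holds on $\P^3$ \cite{Mac14}, on the smooth quadric \cite{Sch14}, on abelian threefolds \cite{MP16,BMS16} and on Fano threefolds of Picard rank one \cite{Li19}.

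Schmidt \cite{Sch17} found that the bound fails on the blow up of $\P^3$ at a point, for $H=-K_X/2$ and the pullback of $\OO_{\P^3}(1)$. Koseki \cite{Kos18} obtained counterexamples on Calabi-Yau threefolds containing a plane. Martinez and Schmidt \cite{MS19} showed that if a divisor can be contracted to a point, then the bound fails for a suitable polarization. All these threefolds have Picard rank at least two. A corrected bound was proposed in \cite{BMSZ17}. It has now been proved by Li, Liu, Perry and Zhao \cite{LLPZ26}, with an error term depending on $(X,H)$. Related bounds for large $\alpha$ are in \cite{CF26,OAI26,Rek26}.

We improve Schmidt's theorem in three ways.
\begin{enumerate}
\item We determine all threefolds on which a line bundle is a counterexample for some $B$. They are exactly those for which the cubic form $M\mapsto M^3$ on divisor classes is not hyperbolic, and then this happens for every polarization (Theorem \ref{thm:line}).
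\item On the blow up of any smooth projective threefold at a point, the conjecture fails for every polarization $H$ and in every half plane $\{(\alpha,B_0+\beta H)\}$, including $B_0=0$ (Theorem \ref{thm:blowup}).
\item Given any polarized threefold $Y$ and any $R>0$, there is a finite cover $X\to Y$ with the same fundamental group, second cohomology and Picard group, such that the conjecture fails on $X$ at \emph{every} $(\alpha,B)$ with $\alpha\le R$ (Theorem \ref{thm:cover}). For $Y=\P^3$ we obtain simply connected threefolds in $\P^7$ whose Picard group is generated by the hyperplane class.
\end{enumerate}
Thus the cubic form can force the conjecture to fail. But no hypothesis on the fundamental group, the Picard group, the ample cone and the cubic form up to scale can force it to hold.

We do not characterize the threefolds on which the conjecture holds for all objects. Nor do we decide whether it can fail on a simply connected Calabi-Yau threefold of Picard rank one.

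\section{Preliminaries}

We recall tilt stability from \cite{BMT14,BMS16}. Let $X$ be a smooth complex projective threefold, $H$ an ample divisor, and $N^1(X)$ the real vector space of numerical divisor classes. For $B\in N^1(X)$ put $\ch^B=e^{-B}\ch$. If $L$ is a nef $\Q$-divisor with $HL^2>0$ and $E\neq0$ is a torsion free sheaf, set
\[
\mu_L(E)=\frac{HL\ch_1^B(E)}{\ch_0(E)}.
\]
We write $\mu_L^+(E)$ and $\mu_L^-(E)$ for the largest and smallest slope in the Harder-Narasimhan filtration. Let $\TT_B$ consist of the sheaves all of whose nonzero torsion free quotients have $\mu_H>0$. Let $\FF_B$ consist of zero and the torsion free sheaves with $\mu_H^+\le0$. On the heart $\Coh^B(X)=\langle\FF_B[1],\TT_B\rangle$ one defines, for $\alpha>0$,
\[
\nu_{\alpha,B}(E)=\frac{H\ch_2^B(E)-\frac{\alpha^2}{2}H^3\ch_0(E)}{H^2\ch_1^B(E)},
\]
with value $+\infty$ if the denominator vanishes.

\begin{defn}
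A nonzero object $E\in\Coh^B(X)$ is $\nu_{\alpha,B}$-\emph{semistable} if $\nu_{\alpha,B}(A)\le\nu_{\alpha,B}(E/A)$ for every nonzero proper subobject $A$. It is \emph{stable} if these inequalities are strict.
\end{defn}

We use the quadratic forms
\begin{align*}
\Delta(E)&=H\big(\ch_1^B(E)^2-2\ch_0(E)\ch_2^B(E)\big),\\
\overline\Delta_B(E)&=\big(H^2\ch_1^B(E)\big)^2-2\big(H^3\ch_0(E)\big)\big(H\ch_2^B(E)\big),\\
Q_{\alpha,B}(E)&=\alpha^2\overline\Delta_B(E)+4\big(H\ch_2^B(E)\big)^2-6\big(H^2\ch_1^B(E)\big)\ch_3^B(E).
\end{align*}
The first is an integer that does not depend on $B$. By the Hodge index theorem $\overline\Delta_B\ge H^3\Delta$.

\begin{conj}[\cite{BMT14,BMS16}]\label{conj}
If $E$ is $\nu_{\alpha,B}$-semistable, then $Q_{\alpha,B}(E)\ge0$.
\end{conj}

The form of the conjecture considered in \cite{Sch17} is the case $B=\beta H$. Replacing $(E,B)$ by $(E\otimes\OO(M),B+M)$ for a divisor $M$ changes neither stability nor $Q$. We need the following facts, for which see \cite[Lemma 2.7, Theorem 3.5, Lemma 4.3 and Appendix B]{BMS16}.

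\begin{thm}[Structure of Tilt Stability]\label{thm:tilt}
Harder-Narasimhan filtrations exist for $\nu_{\alpha,B}$. Let $E\in\Coh^B(X)$ have finite slope $\nu=\nu_{\alpha,B}(E)$.
\begin{enumerate}
\item Where the slope is finite, stability of $E$ is an open condition on $(\alpha,B)$ and semistability is a closed condition. If $E$ is semistable but not stable, then it is an extension of two semistable objects of slope $\nu$.
\item If $E$ is semistable, then it is semistable of finite slope at every $(\alpha',B+\beta H)$ with $\alpha'>0$ and $\alpha'^2+(\beta-\nu)^2=\alpha^2+\nu^2$. At the top point $\beta=\nu$ its slope is zero.
\item There is a constant $C_H\ge0$, depending only on $(X,H)$, such that $\Delta(E)+C_H(H^2\ch_1^B(E))^2\ge0$ whenever $E$ is semistable.
\item If $E$ is a line bundle and $B$ is rational, then $E$ is stable for $\alpha\gg0$.
\end{enumerate}
\end{thm}

We also use the classical Bogomolov inequality in the form of \cite[Theorem 3.2]{Lan04}: for $L$ as above, every $\mu_L$-semistable torsion free sheaf satisfies $\Delta\ge0$.

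Finally, we need a Lefschetz theorem of Goresky and MacPherson.

\begin{thm}\label{thm:lef}
Let $\Sigma$ be a projective variety of dimension $n$, let $f:\Sigma\to\P^r$ be finite, and let $\Pi\subset\P^r$ be a linear subspace of codimension $c$. If $f^{-1}(\Pi)$ lies in a smooth connected open subvariety $\Sigma^\circ\subset\Sigma$, then $\pi_i(\Sigma^\circ,f^{-1}(\Pi))=0$ for $i\le n-c$.
\end{thm}

With a small neighborhood $\Pi_\varepsilon$ of $\Pi$ in place of $\Pi$, this is \cite[Theorem 9.1]{FL81} for the quasi-finite map $f|_{\Sigma^\circ}$; see also \cite[Part II, Chapter 1]{GM88}. Since $f$ is proper, for small $\varepsilon$ the set $f^{-1}(\Pi_\varepsilon)$ lies in $\Sigma^\circ$ and has $f^{-1}(\Pi)$ as a deformation retract \cite{Dur83}.

\section{Counterexamples}

\subsection{Line bundles}

Let $L\in N^1(X)$ satisfy $L^3>0$. The cubic form of $X$ is \emph{hyperbolic} with respect to $L$ if, for every $M\in N^1(X)$, the polynomial $p(t)=(M+tL)^3$ has only real roots. By a theorem of G\aa rding \cite{Gar59}, this property depends only on the connected component of $L$ in the set of classes with positive cube. In particular, it is the same for all nef and big classes $L$, and we then simply call the cubic form hyperbolic.

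If $p$ has real roots $t_i$ and $u_i=1/(t-t_i)$, then
\[
2p'^2-3pp''=p^2\Big(3\sum u_i^2-\big(\textstyle\sum u_i\big)^2\Big)\ge0.
\]
Evaluating at $t=0$, we see that hyperbolicity with respect to $L$ implies Newton's inequality
\begin{equation}\label{eq:newton}
(LM^2)^2\ge(L^2M)(M^3)\qquad\text{for all }M\in N^1(X).
\end{equation}

Schmidt proves stability along one vertical line by using that $H^2\ch_1^B$ is small there. The next lemma combines this idea with the discriminant argument of \cite[Section 3]{BMS16}.

\begin{lem}\label{lem:small}
Let $B$ be rational with $H^2B<0$ and $C_H(H^2B)^2<1$. Then $\OO_X$ is $\nu_{\alpha,B}$-stable for all $\alpha>0$.
\end{lem}

\begin{proof}
Suppose not. By parts (1) and (4) of Theorem \ref{thm:tilt}, for some $\alpha$ the object $\OO_X$ is an extension of two semistable objects $A_1,A_2$ of the same finite slope. We have $0<H^2\ch_1^B(A_i)<-H^2B$, so part (3) gives $\Delta(A_i)>-1$. As $\Delta(A_i)$ is an integer, it is nonnegative.

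Let $(\alpha',B')$ be the top point given by part (2), where all three objects have slope zero. Put $r_i=\ch_0(A_i)$ and $a_i=\ch_1^{B'}(A_i)$. Then $H^2a_i>0$ and
\[
Ha_i^2=\Delta(A_i)+r_i^2\alpha'^2H^3\ge r_i^2\alpha'^2H^3,\qquad H(a_1+a_2)^2=\alpha'^2H^3,
\]
where the last equality uses $\Delta(\OO_X)=0$. Since $r_1+r_2=1$, we may assume $r_1\ge1$. Then $Ha_1^2\ge\alpha'^2H^3>0$ and $Ha_2^2\ge0$, and the Hodge index theorem gives $Ha_1a_2>0$. Hence $H(a_1+a_2)^2>\alpha'^2H^3$, a contradiction.
\end{proof}

\begin{thm}\label{thm:line}
For every smooth projective threefold $X$ and every ample divisor $H$, the following are equivalent.
\begin{enumerate}
\item The cubic form of $X$ is not hyperbolic.
\item There is a class $M\in N^1(X)$ with $(HM^2)^2<(H^2M)(M^3)$.
\item Some line bundle violates Conjecture \ref{conj} at some $(\alpha,B)$.
\end{enumerate}
If these conditions hold, then there are arbitrarily small rational $\alpha$ and $B$ such that $\OO_X$ is $\nu_{\alpha,B}$-stable and $Q_{\alpha,B}(\OO_X)<0$.
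\end{thm}

\begin{proof}
By \eqref{eq:newton}, (2) implies (1). Conversely, assume that (2) is false and let $p(t)=(M+tH)^3$. Then $2p'^2\ge3pp''$ on the whole real line. By the Hodge index theorem, $p'(t)=3H(M+tH)^2$ has real roots $t_1\le t_2$. If $t_1=t_2$, the same theorem gives $M+t_1H\equiv0$, so $p$ has a triple root. If $t_1<t_2$, then $p''(t_1)<0<p''(t_2)$, and hence $p(t_1)\ge0\ge p(t_2)$. In both cases all roots of $p$ are real. Thus (1) and (2) are equivalent.

For a line bundle $E$ and $M=\ch_1^B(E)$ we have
\[
Q_{\alpha,B}(E)=\alpha^2\overline\Delta_B(E)+(HM^2)^2-(H^2M)(M^3),
\]
and $\overline\Delta_B(E)\ge0$. So (3) implies (2).

Now let $M$ be as in (2). The inequality is open and homogeneous of degree four in $M$, and it forces $H^2M\ne0$. We may therefore take $M$ rational and arbitrarily small, with $H^2M>0$. For $B=-M$, Lemma \ref{lem:small} shows that $\OO_X$ is stable for all $\alpha>0$. By the formula above, $Q_{\alpha,B}(\OO_X)<0$ for small $\alpha$.
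\end{proof}

This applies to all the contractions considered in \cite{MS19}.

\begin{cor}
Suppose that a birational morphism from $X$ to a projective variety contracts a prime divisor $D$ to a point. Then for every polarization, $\OO_X$ violates Conjecture \ref{conj} at some $(\alpha,B)$.
\end{cor}

\begin{proof}
Let $L$ be the pullback of an ample class. It is nef and big, and $L|_D\equiv0$. Assume that the cubic form is hyperbolic. Applying \eqref{eq:newton} to $M=N+tD$, we see that the polynomial $t\mapsto(N+tD)^3$ is bounded above whenever $L^2N>0$. Adding a multiple of $L$ to $N$ changes this polynomial only by a constant, so it is bounded above for every $N$. Replacing $(N,t)$ by $(-N,-t)$ shows that it is also bounded below, hence constant. But for $N=H$ its linear coefficient is $3H^2D>0$. Now apply Theorem \ref{thm:line}.
\end{proof}

\begin{ex}
Let $X$ be the blow up of $\P^3$ along a smooth connected curve of degree $d$ and genus $g$. Its cubic form is $x^3-3dxy^2+(4d+2g-2)y^3$, with discriminant $108\big(d^3-(2d+g-1)^2\big)$. So a line bundle on $X$ is a counterexample for some $B$ if and only if $g>d^{3/2}-2d+1$.
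\end{ex}

\subsection{Blow ups}

Theorem \ref{thm:line} requires the freedom to choose $B$. To treat a prescribed $B$ we use sheaves supported on a divisor, as in \cite{Kos18,MS19}. We first prove a lemma by varying the polarization, in the spirit of Bogomolov's instability theorem \cite[Section 7.3]{HL10}.

\begin{lem}\label{lem:two}
Let $B$ be rational and let $L_0,L_1$ be nef $\Q$-divisors with $HL_i^2>0$. If a nonzero torsion free sheaf $E$ satisfies $\mu^-_{L_0}(E)\ge0\ge\mu^+_{L_1}(E)$, then $H\ch_2^B(E)\le0$.
\end{lem}

\begin{proof}
We use induction on the rank. Some rational convex combination $L$ of $L_0$ and $L_1$ satisfies $\mu_L(E)=0$, and $HL^2>0$. If $E$ is $\mu_L$-semistable, then the Bogomolov inequality and the Hodge index theorem give
\[
2\ch_0(E)\,H\ch_2^B(E)\le H\ch_1^B(E)^2\le0.
\]
Otherwise there is an exact sequence $0\to E'\to E\to E''\to0$ of nonzero torsion free sheaves with $\mu_L^-(E')>0\ge\mu_L^+(E'')$. The inductive hypothesis applies to $E'$ with the pair $(L,L_1)$, and to $E''$ with the pair $(L_0,L)$.
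\end{proof}

Case (a) of the next proposition is the bound on walls used in \cite{MS19}. Case (b) is what removes the restriction on the polarization. Negative curves play a related role on surfaces in \cite{AM16}.

\begin{prop}\label{prop:stable}
Let $D$ be a prime divisor and let $F$ be a torsion free sheaf of rank one on $D$. Put $\nu=\nu_{\alpha,B}(F)$. Then $F$ is $\nu_{\alpha,B}$-semistable in each of the following cases.
\begin{enumerate}
\item[(a)] $\sqrt{\alpha^2+\nu^2}\ge H^2D/(2H^3)$.
\item[(b)] $-D|_D\equiv\lambda H|_D$ for some $\lambda>0$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (b) we may assume that $B$ is rational, because semistability is closed. By Theorem \ref{thm:tilt}(2) we may then assume in both cases that $\nu=0$, that is, $H\ch_2^B(F)=0$.

Suppose that $F$ is not semistable and let $A$ be its first Harder-Narasimhan factor. It is a sheaf in $\TT_B$, and it is semistable with $\nu_{\alpha,B}(A)>0$. Taking cohomology gives an exact sequence of sheaves
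\[
0\to K\to A\to F\to T\to0
\]
with $K\in\FF_B$. The map $A\to F$ is nonzero, so $T$ has dimension at most one. Hence $A$ and $K$ have the same rank $r$, and $\ch_1(A)=\ch_1(K)+D$.

If $r=0$, then $A\subset F$ and $\nu_{\alpha,B}(A)\le0$. So $r\ge1$. If $A$ had torsion, the torsion subsheaf would embed in $F$ and have first Chern class $D$. The quotient of $A$ by it would then have slope $\mu_H(K)\le0$, contradicting $A\in\TT_B$. So $A$ is torsion free, and
\begin{equation}\label{eq:pos}
H\ch_2^B(K)\ge H\ch_2^B(A)>\frac{r\alpha^2}{2}H^3>0.
\end{equation}

(a) Let $E$ be $A$ or $K$. The Harder-Narasimhan factors of $E$ for $\mu_H$ have slopes of one sign. Adding their Bogomolov inequalities gives $(H^2\ch_1^B(E))^2\ge2H^3\cdot H\ch_2^B(E)$. By \eqref{eq:pos} we obtain
\[
H^2D=H^2\ch_1^B(A)-H^2\ch_1^B(K)>2\alpha H^3,
\]
contrary to the hypothesis.

(b) Put $L=H+D/\lambda$. This $\Q$-divisor has degree zero on curves in $D$ and positive degree on all other curves. So it is nef, $HLD=0$, and $HL^2=H^2L>0$.

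We claim that $\mu_L^-(A)>0$. Let $A'\subset A$ be the part of the Harder-Narasimhan filtration for $\mu_L$ with positive slopes, and suppose $A'\ne A$. Let $A_+\subset A'$ be the largest subsheaf lying in $\TT_B$. Then
\[
\mu_H^-(A/A')>0\ge\mu_L^+(A/A'),\qquad\mu_L^-(A'/A_+)>0\ge\mu_H^+(A'/A_+),
\]
the second statement being void if $A'=A_+$. Lemma \ref{lem:two} gives $H\ch_2^B(A/A_+)\le0$. Thus $A/A_+$ is a quotient of $A$ in $\Coh^B(X)$ with $\nu_{\alpha,B}(A/A_+)<0$. This contradicts the semistability of $A$ and proves the claim.

Every torsion free quotient of $K$ embeds in a torsion free quotient of $A$, with cokernel supported on $D$. Since $HLD=0$, it follows that $\mu_L^-(K)>0\ge\mu_H^+(K)$. Lemma \ref{lem:two} now contradicts \eqref{eq:pos}.
\end{proof}

\begin{thm}\label{thm:blowup}
Let $D\subset X$ be a prime divisor with $-D|_D\equiv\lambda H|_D$ for some $\lambda>0$, and assume $B|_D\equiv bH|_D$. Then $\OO_D$ is $\nu_{\alpha,B}$-semistable for all $\alpha>0$, and
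\[
Q_{\alpha,B}(\OO_D)=(H^2D)^2\big(\alpha^2-b(\lambda-b)\big).
\]
In particular, if $X$ contains a plane with negative normal bundle, for instance if $X$ is the blow up of a smooth projective threefold at a point, then for every $H$ and every $B_0\in N^1(X)$ Conjecture \ref{conj} fails at some point $(\alpha,B_0+\beta H)$.
\end{thm}

\begin{proof}
Semistability is Proposition \ref{prop:stable}(b). Put $d=H^2D$. From $\ch(\OO_D)=1-e^{-D}$ we get
\[
H^2\ch_1^B=d,\qquad H\ch_2^B=\Big(\frac\lambda2-b\Big)d,\qquad\ch_3^B=\Big(\frac{\lambda^2}6-\frac{b\lambda}2+\frac{b^2}2\Big)d,
\]
which gives the formula. If $D\cong\P^2$, both proportionality conditions hold for all $H$ and $B$. Choose $\beta$ so that $b=\lambda/2$, and take $\alpha<\lambda/2$.
\end{proof}

For comparison, the criterion of \cite{MS19} requires $\lambda>H^2D/H^3$ in this situation. On the blow up of $\P^3$ at a point, that condition already excludes an open set of polarizations.

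\subsection{Finite covers}

The remaining counterexamples are obtained by pulling back one fixed affine variety along general polynomials. This is the method of key varieties of Corti and Reid \cite{CR02}; key varieties of the same codimension appear in \cite{CD20}. Ours comes from the classical space of controllable linear systems.

Let $V=\mathfrak{sl}_3\oplus\C^3\oplus\C^3$. Let $V^\circ\subset V$ be the open set of triples $(\theta,v,w)$ such that $v$ and $w$ generate $\C^3$ as a $\C[\theta]$-module. Equivalently, no $\theta$-invariant plane contains both $v$ and $w$. Write $[\,\cdot,\cdot,\cdot\,]$ for the determinant of three vectors. We define an $\SL_3$-invariant map $q=(q_1,\dots,q_{10}):V\to\C^{10}$ by $\det(t-\theta)=t^3+q_1t+q_2$ and
\[
q_3=[v,\theta v,\theta^2v],\quad q_{4+j}=[v,\theta v,\theta^jw],\quad q_{7+j}=[w,\theta w,\theta^jv],\quad q_{10}=[w,\theta w,\theta^2w],
\]
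where $j=0,1,2$.

\begin{lem}\label{lem:key}
The image $U=q(V^\circ)$ is a smooth closed subvariety of $\C^2\times(\C^8\setminus0)$ of dimension six, and $V^\circ\to U$ is a principal $\SL_3$-bundle. Moreover, $U$ is connected, $\pi_1(U)=\pi_2(U)=0$, and the divisor $U_0=\{q_3=0\}$ on $U$ is reduced and irreducible.
\end{lem}

\begin{proof}
Let $P$ be the $3\times6$ matrix with columns $v,\theta v,\theta^2v,w,\theta w,\theta^2w$. By Cayley-Hamilton, $V^\circ$ is the locus where $P$ has rank three, and $\theta P=PC$ for a $6\times6$ matrix $C$ depending only on $q_1,q_2$. Locally $P$ has a regular right inverse $P'$, and then $\theta=PCP'$. Hence $(q_1,q_2,P)$ is an equivariant closed embedding of $V^\circ$ into the product of $\C^2$ with the space of matrices of rank three. By the Pl\"ucker embedding, $q_1,q_2$ and the twenty maximal minors of $P$ exhibit $V^\circ$ as a principal $\SL_3$-bundle over a closed subvariety of $\C^2\times(\C^{20}\setminus0)$. This subvariety is smooth of dimension $14-8=6$.

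For the first assertion it remains to show that every minor is a $\C[q_1,q_2]$-linear combination of the eight minors $q_3,\dots,q_{10}$. By symmetry it suffices to treat those with two columns from $v$ and one from $w$. Define a linear map on $\C[x_1,x_2,x_3]$ by
\[
\langle x_1^ix_2^jx_3^l\rangle=[\theta^iv,\theta^jv,\theta^lw].
\]
It changes sign when $x_1$ and $x_2$ are exchanged. By multiplicativity of the determinant, multiplying the argument by $\prod(t-x_i)$ multiplies the value by $t^3+q_1t+q_2$. So symmetric polynomials act through $\C[q_1,q_2]$. Over the symmetric polynomials, the polynomials antisymmetric in $x_1,x_2$ are generated by $(x_2-x_1)x_3^j$ for $j=0,1,2$. These have the values $2q_{4+j}$, as required.

The complement of $V^\circ$ has dimension at most $2+6+4=12$: choose a plane, a matrix $\theta$ preserving it, and two vectors in it. So it has codimension at least two, and $\pi_1(V^\circ)=\pi_2(V^\circ)=0$. As $\SL_3$ is connected and simply connected, $\pi_1(U)=\pi_2(U)=0$.

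Finally, $q_3$ vanishes if and only if $v$ lies in an invariant plane. Its zero set in $V$ is therefore the image of a vector bundle over $\P^2$, and is irreducible. If $\theta$ is diagonal with distinct eigenvalues, then $q_3$ is a nonzero multiple of the product of the coordinates of $v$. So the divisor of $q_3$ is reduced.
\end{proof}

Fix an integer $k\ge2$. The group $G=\{(h,s)\in\GL_3\times\C^*:\det h=s^{-2}\}$ acts on $V$ by
\[
(\theta,v,w)\mapsto(sh\theta h^{-1},\,hv,\,s^khw).
\]
It multiplies $q_i$ by $s^{d_i}$, where
\[
(d_1,\dots,d_{10})=(2,\,3,\,1,\,k-1,\,k,\,k+1,\,2k-1,\,2k,\,2k+1,\,3k+1).
\]
So $U$, $U_0$ and the closure $\overline U\subset\C^{10}$ are invariant under the $\C^*$-action with these positive weights.

Let $(Y,H)$ be a smooth polarized threefold, and embed it in $\P^N$ by a very ample multiple $L=mH$. Let $Y'\subset\P^{N+4}$ be the cone over $Y$ with vertex $\Lambda\cong\P^3$. Then $W=Y'\setminus\Lambda$ is the total space of $\OO_Y(L)^{\oplus4}$, and is smooth of dimension seven. Choose general forms $\Phi=(\Phi_1,\dots,\Phi_{10})$ of degrees $d_1,\dots,d_{10}$ on $\C^{N+5}$, and define
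\[
X_k=\{[z]\in Y':\Phi(z)\in\overline U\},\qquad D=X_k\cap\{\Phi_3=0\}.
\]

\begin{lem}\label{lem:cover}
The variety $X_k$ is a smooth connected threefold contained in $W$, and $D$ is a prime divisor on it. The projection $\pi:X_k\to Y$ is finite and surjective. It induces isomorphisms on $\pi_1$, on $H^2(-,\Z)$ and on Picard groups.
\end{lem}

\begin{proof}
For $z\ne0$, the linear map $\Phi\mapsto\Phi(z)$ is onto $\C^{10}$. Hence, for general $\Phi$, preimages of given invariant subvarieties have the expected codimension or are empty, and $\Phi$ is transversal over $W$ to given smooth ones. The set $\overline U\setminus U\subset\C^2\times0$ has codimension at least eight, so its preimage in $Y'$ is empty. As $\overline U$ has codimension four, $X_k$ misses $\Lambda$. Thus $X_k$ lies in $W$, maps to $U$, and is smooth of pure dimension three or empty. The projection to $Y$ is proper and affine, hence finite.

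Consider the weighted projective space with coordinates $y_i$ of weight $d_i$ and $z_0,\dots,z_{N+4}$ of weight one. Let $\Sigma$ be the subvariety whose affine cone is the product of $\overline U$ with the affine cone over $Y'$. It has dimension $13$. The ten equations $y_i=\Phi_i(z)$ cut out a copy of $X_k$ in $\Sigma$, which is therefore not empty. It lies in the smooth connected open set $\Sigma^\circ$ where $y\in U$ and $[z]\in W$.

Suitable powers of the $y_i-\Phi_i(z)$ and of the $z_j$ define a finite map from $\Sigma$ to an ordinary projective space. Under this map $X_k$ is the preimage of a linear subspace of codimension ten. Theorem \ref{thm:lef} gives $\pi_i(\Sigma^\circ,X_k)=0$ for $i\le3$. Furthermore, $\Sigma^\circ\to W$ is a fiber bundle with fiber $U$, and $W\to Y$ is a homotopy equivalence. By Lemma \ref{lem:key}, $\pi$ is bijective on $\pi_0,\pi_1,\pi_2$ and surjective on $\pi_3$. So it is an isomorphism on $H^1(-,\Z)$ and $H^2(-,\Z)$. By Hodge theory it is an isomorphism on $H^1(\OO)$ and $H^2(\OO)$, and the exponential sequence gives the claim on Picard groups.

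The hyperplane section $D$ is the preimage of $U_0$. It has dimension two and is generically reduced, by transversality to the smooth locus of $U_0$. Irreducibility follows as in the usual proof of Bertini's theorem. The values of $\Phi$ at two distinct points of $W$ can be prescribed independently. Since $U_0$ is irreducible, so is the space of triples $([z],[z'],\Phi)$ with $[z]\ne[z']$ and $\Phi(z),\Phi(z')\in U_0$. If the general $D$ were reducible, then pairs of points on the same component and pairs on different components would give distinct components of this space.
\end{proof}

We keep the letters $H$ and $L$ for the pullbacks to $X_k$. Note that $D\in|L|$.

\begin{lem}\label{lem:sheaf}
There is a torsion free sheaf $F$ of rank one on $D$ such that, for $B_k=-\frac{k+2}{2}L$,
\[
\ch^{B_k}(F)\equiv\big(0,\,L,\,0,\,\gamma_kL^3\big),\qquad\gamma_k=\frac{k^2-6k+6}{24}.
\]
\end{lem}

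\begin{proof}
The tuples $(\theta,v,w,z)$ with $(\theta,v,w)\in V^\circ$, $[z]\in X_k$ and $q(\theta,v,w)=\Phi(z)$ form a principal $G$-bundle over $X_k$, where $G$ acts on $z$ through $s$. The character $s$ corresponds to $\OO(L)$. The representation $h$ gives a vector bundle $\MM$ of rank three with $c_1(\MM)=-2L$, together with
\[
\theta:\MM\to\MM(L),\qquad v\in H^0(\MM),\qquad w\in H^0(\MM(kL)).
\]
The map $(v,\theta v,\theta^2v)$ has determinant $\Phi_3$. We define $F$ by
\begin{equation}\label{eq:res}
0\to\OO\oplus\OO(-L)\oplus\OO(-2L)\xrightarrow{(v,\theta v,\theta^2v)}\MM\to F\to0.
\end{equation}
It is annihilated by $\Phi_3$ and has $\ch_1(F)=D$. It is pure because its projective dimension is one. So it is torsion free of rank one on $D$.

Write $c_i=c_i(\MM)$. On the bundle $\P(\MM)$ of rank one quotients, let $0\to\KK\to\MM\to\OO(\xi)\to0$ be the tautological sequence. The images of $v$, $w$ and $\theta|_\KK$ define a section of
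\[
\OO(\xi)\oplus\OO(\xi+kL)\oplus\KK^\vee(\xi+L).
\]
A zero of this section would be a $\theta$-invariant plane containing $v$ and $w$, so there is none. The top Chern class therefore vanishes. Using $c_1(\KK)=-\xi-2L$ and $c_2(\KK)=\xi^2+2L\xi+c_2$, this reads
\begin{equation}\label{eq:euler}
\xi\,(\xi+kL)\,(3\xi^2+7L\xi+3L^2+c_2)=0.
\end{equation}
The classes $\xi,\xi^2,\xi^3,\xi^4,\xi^5$ push forward to
\[
0,\quad1,\quad-2L,\quad4L^2-c_2,\quad-8L^3+4Lc_2+c_3.
\]
Pushing forward \eqref{eq:euler} and its product with $\xi$ gives
\[
(k+1)L^2-2c_2=0,\qquad3c_3+(k-2)L^3+(3-2k)Lc_2=0.
\]
Hence, with rational coefficients, $c_2=\frac{k+1}{2}L^2$ and $c_3=\frac{(k-1)(2k-1)}{6}L^3$. By \eqref{eq:res},
\[
\ch(F)=\Big(0,\ L,\ -\frac{k+2}{2}L^2,\ \frac{2k^2+3k+9}{12}L^3\Big).
\]
Twisting by $B_k$ kills the term of degree two. The coefficient of $L^3$ becomes $\frac{2k^2+3k+9}{12}-\frac{(k+2)^2}{8}=\gamma_k$.
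\end{proof}

\begin{thm}\label{thm:cover}
Let $(Y,H)$ be a smooth polarized threefold and let $R>0$. There are a smooth projective threefold $X$ and a finite surjective morphism $\pi:X\to Y$ with the following properties.
\begin{enumerate}
\item $\pi$ induces isomorphisms on fundamental groups, on $H^2(-,\Z)$ and on Picard groups.
\item For the polarization $\pi^*H$, every $B\in N^1(X)$ and every $0<\alpha\le R$, there is a $\nu_{\alpha,B}$-semistable sheaf $E$ with $Q_{\alpha,B}(E)<0$.
\end{enumerate}
\end{thm}

\begin{proof}
We take $X=X_k$ for large $k$, so that (1) is Lemma \ref{lem:cover}. Identify $N^1(X)$ with $N^1(Y)$. Choose a compact set $S\subset N^1(Y)$ whose translates by classes of line bundles cover $N^1(Y)$, and such that $H^2B'/H^3\ge m/2$ for all $B'\in S$. This choice does not depend on $k$.

The sheaf $E$ will be a twist of $F$ by a line bundle. So we may assume $B=B_k+B'$ with $B'\in S$, and take $E=F$. By Lemma \ref{lem:sheaf}, $\nu_{\alpha,B}(F)=-H^2B'/H^3$. Since $H^2D/(2H^3)=m/2$, Proposition \ref{prop:stable}(a) shows that $F$ is semistable for all $\alpha>0$. Moreover,
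\begin{equation}\label{eq:Q}
\frac{Q_{\alpha,B}(F)}{(\deg\pi)^2}=\alpha^2(H^2L)^2+4(HLB')^2-3(H^2L)(LB'^2)-6\gamma_k(H^2L)L^3,
\end{equation}
where the intersection numbers on the right are taken on $Y$. For $\alpha\le R$ and $B'\in S$, the first three terms are bounded independently of $k$. Since $\gamma_k\to\infty$, the right hand side is negative for large $k$.
\end{proof}

\begin{cor}\label{cor:P7}
For every $k\ge6$ there is a smooth simply connected threefold $X_k\subset\P^7$, with Picard group generated by the hyperplane class $H$, on which Conjecture \ref{conj} fails at every $(\alpha,\beta H)$ with $4\alpha^2<k^2-6k+2$.
\end{cor}

\begin{proof}
Take $Y=\P^3$ and $m=1$, so that $Y'=\P^7$. After twisting $F$ by a line bundle, we may write $\beta H=B_k+\beta'H$ with $1/2\le|\beta'|\le1$. Then $F$ is semistable by Proposition \ref{prop:stable}(a). The right hand side of \eqref{eq:Q} is $\alpha^2+\beta'^2-(k^2-6k+6)/4$, which is negative.
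\end{proof}

\begin{rem}
By \cite[Theorem 1.1]{LLPZ26} there is a constant $\mathsf C=\mathsf C(X,H)$ such that every semistable object satisfies
\[
Q_{\alpha,B}+6\,\mathsf C\,(H^2\ch_1^B)\sqrt{\overline\Delta_B}\ge0.
\]
Applying this to $F$ at $\alpha=1/2$ and $B=B_k$ gives $\mathsf C(X_k,H)\ge(k-1)(k-5)/24$ for the threefolds of Corollary \ref{cor:P7}. So the constant is unbounded even among simply connected threefolds whose Picard group is generated by a very ample class. The same corollary shows that no lower bound on $\alpha$ makes Conjecture \ref{conj} true for all of them at once.
\end{rem}

\end{document}
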